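\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\IC}{{\bf C}}
\newcommand{\IQ}{{\bf Q}}
\newcommand{\IR}{{\bf R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\moduli}[1][g]{\mathcal{M}_{#1}}
\newcommand{\omoduli}[1][g]{\Omega\mathcal{M}_{#1}}
\newcommand{\GL}{\mathrm{GL}_2^+(\IR)}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Non-arithmetic Teichm\"uller curves\\ in strata of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a stratum of holomorphic one-forms of genus $g$ whose codimension is at most $\sqrt{g/48}$ contains only finitely many non-arithmetic Teichm\"uller curves. No assumption is made on primitivity or on the degree of the trace field.

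By a theorem of Eskin, Filip and Wright, an infinite family of such curves produces a four-dimensional invariant subvariety of rank two. We bound the genus of this subvariety in terms of the multiple zeros alone. Its Hodge structure provides a flow whose lift to the universal curve is regular at the simple zeros. The Picard--Fuchs operator of this flow turns the flat coordinate into a meromorphic function of small degree, and the derivatives of this function control the genus.
\end{abstract}

\section{Introduction}

The bundle $\omoduli$ of non-zero holomorphic one-forms on Riemann surfaces of genus $g\geq 2$ is the union of the strata $\omoduli(m_1,\dots,m_n)$, indexed by the orders of the zeros. The group $\GL$ acts on each stratum. A closed orbit projects to an algebraic curve in $\moduli$ that is totally geodesic for the Teichm\"uller metric, and we call both the orbit and its image a \emph{Teichm\"uller curve}. It is \emph{arithmetic} if its trace field is $\IQ$, and \emph{algebraically primitive} if its trace field has degree $g$.

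Every stratum contains infinitely many arithmetic Teichm\"uller curves. The basic finiteness problem is to decide which strata contain infinitely many others. Bainbridge, Habegger and M\"oller \cite{BHM} proved finiteness of the algebraically primitive curves in genus three. Eskin, Filip and Wright \cite{EFW} extended this to all curves of a fixed genus whose trace field has degree at least three. Quadratic trace fields remain. For them the answer depends on the stratum, and a new infinite family has just been found in genus $13$ \cite{Lam}.

We solve the problem for the strata in which most zeros are simple. Let
\[
N=\sum_{m_i\geq 2} m_i
\]
be the total order of the multiple zeros.

\begin{theorem}\label{thm:main}
If $g\geq 12N^2$, then the stratum $\omoduli(m_1,\dots,m_n)$ contains only finitely many non-arithmetic Teichm\"uller curves.
\end{theorem}

The codimension of the stratum in $\omoduli$ is $\sum(m_i-1)\geq N/2$. The theorem therefore applies to all strata of codimension at most $\sqrt{g/48}$. In particular, among the strata of a given codimension, in all genera together, only finitely many contain an infinite family of non-arithmetic Teichm\"uller curves. In codimension one a separate argument gives a much better range.

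\begin{theorem}\label{thm:codimone}
For every $g\geq5$ the stratum $\omoduli(2,1^{2g-4})$ contains only finitely many non-arithmetic Teichm\"uller curves.
\end{theorem}

These results are a partial solution of the finiteness problem. They say nothing when $N$ is comparable to $g$, and so they do not decide whether $\moduli[5]$ contains infinitely many primitive Teichm\"uller curves. The range of strata is explicit, but we obtain no bound for the number of curves, because we rely on \cite{EFW}. We now describe the steps of the proof.

\paragraph{Invariant subvarieties of rank two.}
By \cite{EFW}, all but finitely many non-arithmetic Teichm\"uller curves of a stratum lie in arithmetic invariant subvarieties of rank two and dimension four. These have not been classified. Our main work is the following bound for them.

\begin{theorem}\label{thm:genus}
If $\omoduli(m_1,\dots,m_n)$ contains an arithmetic invariant subvariety of rank two and dimension four, then $N\geq2$ and $g<12N^2-6N$.
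\end{theorem}

\paragraph{A flow that is regular at simple zeros.}
At a point $(X,\omega)$ of such a subvariety, the tangent space contains a second holomorphic one-form $\alpha$. Moving in the direction of $\alpha$ defines a local flow. In \S\ref{sec:flow} we lift this flow to a meromorphic vector field $\delta$ on the universal curve. At a zero of order $m$ the pole of $\delta$ has order at most $m-1$, so there is no pole at a simple zero. Tangent directions given by holomorphic forms were used by Kahn and Wright \cite{KW}, who compared the Hodge and Teichm\"uller norms and observed that orbit closures in the principal stratum of quadratic differentials have totally geodesic projections. We need a statement in the opposite direction: the Hodge structure on the tangent space must move along the flow (Proposition~\ref{prop:moves}). This already disposes of the case $N=0$.

\paragraph{A function of small degree.}
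Along the flow, the periods of $\omega$ are annihilated by a differential operator $L$ of order four. Applying $L$ to the multivalued flat coordinate $z=\int\omega$ gives a single-valued function $f$. The idea of applying a Picard--Fuchs operator to an incomplete integral is due to Manin \cite{Manin}. The point here is that $f$ has poles only at the multiple zeros, so its degree is less than $3N$ whatever the genus. In \S\ref{sec:genus} we show that $\omega$ descends to the curve whose function field is generated by $f,\delta f,\delta^2f,\dots$. Castelnuovo's inequality bounds the genus of that curve, and the zeros of $f$ bound the ramification of $X$ over it.

\paragraph{Earlier work on finiteness and classification.}
A Teichm\"uller curve is \emph{primitive} if it is not obtained from a smaller genus by a covering construction. Infinite families of primitive curves are known in $\omoduli[2](2)$ by Calta \cite{Calta} and McMullen \cite{McM03}, in $\omoduli[3](4)$ and $\omoduli[4](6)$ by McMullen \cite{McMPrym}, in $\omoduli[4](2,2,2)$ and $\omoduli[4](3,3)$ by \cite{MMW} and \cite{EMMW}, and in $\omoduli[13](2^{12})$ by Lam \cite{Lam}. None of these strata has a simple zero. Branching over periodic points gives infinite families with simple zeros, so a condition such as the one in Theorem~\ref{thm:main} is needed.

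McMullen \cite{McMtor} showed that the regular decagon generates the only non-arithmetic curve in $\omoduli[2](1,1)$. Lanneau and M\"oller \cite{LM} obtained finiteness and non-existence results for quadratic trace fields in Prym loci of genus three. Invariant subvarieties of rank two have been classified in hyperelliptic components by Apisa \cite{Apisa} and studied in $\omoduli[4](6)$ by Saldin and Yang \cite{SY}. Totally geodesic subvarieties are the subject of \cite{Jia} and \cite{Contr}. For algebraically primitive curves in hyperelliptic components there are classification theorems of Winsor \cite{Winsor} and Lee \cite{Lee1,Lee2}.

\section{Background on Teichm\"uller curves and invariant subvarieties}\label{sec:background}

We collect the results from the literature that we use, and deduce a lemma on coverings.

\paragraph{Invariant subvarieties.}
Let $Z$ be the set of zeros of $\omega$. The class $[\omega]\in H^1(X,Z;\IC)$ gives local coordinates on the stratum. By \cite{EMM}, the closure $\cN$ of a $\GL$-orbit is locally a finite union of linear subspaces defined over $\IR$. By \cite{Filip2} it is an algebraic variety. We call it an \emph{invariant subvariety}. We work on its smooth locus and pass to a finite cover on which there is a universal curve with labelled zeros.

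Let $p\colon H^1(X,Z;\IC)\to H^1(X;\IC)$ be the natural map and put $V=p(T\cN)$. The intersection form $Q$ is non-degenerate on $V$ \cite{AEM}. The \emph{rank} of $\cN$ is $\frac12\dim V$, and $\cN$ is \emph{arithmetic} if $T\cN$ is defined over $\IQ$. A Teichm\"uller curve is an invariant subvariety of dimension two, whose field of definition is its trace field. The following is the case of \cite[Theorem~1.5]{EFW} that we need.

\begin{theorem}[Eskin--Filip--Wright]\label{thm:EFW}
In any stratum, all but finitely many non-arithmetic Teichm\"uller curves are contained in an arithmetic invariant subvariety of rank two and dimension four.
\end{theorem}

From now on $\cN$ denotes such a subvariety. Thus $p\colon T\cN\to V$ is an isomorphism. We put
\[
F=V\cap H^0(X,\Omega^1_X).
\]

\begin{theorem}[Filip \cite{Filip1,Filip2}]\label{thm:Filip}
The space $V$ is a Hodge substructure of $H^1(X)$, so $\dim F=2$. For every $\alpha\in F$, the class of $\alpha$ in $H^1(X,Z;\IC)$ lies in $T\cN$.
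\end{theorem}

\begin{rem}
In our situation this also follows from M\"oller's theorems \cite{MoVHS,MoPer}. Teichm\"uller curves with quadratic trace field are dense in $\cN$ \cite{EFW}. At a point of such a curve, $F$ is spanned by $\omega$ and the conjugate eigenform $\omega^\sigma$. The torsion condition attaches to each relative cycle $\gamma$ a rational absolute cycle $\gamma'$ such that $\omega$ and $\omega^\sigma$ both vanish on $\gamma-\gamma'$. As $T\cN$ is the smallest rational subspace containing $[\omega]$, the linear forms $\gamma-\gamma'$ cut it out of $p^{-1}(V)$. Hence $[\omega^\sigma]\in T\cN$. Finally, it is a closed condition that $T\cN$ contains two independent holomorphic forms.
\end{rem}

\paragraph{The derivative of the period map.}
Write $(a,b)=\frac i2\int_X a\wedge\bar b$ for the Hodge inner product of holomorphic one-forms, and $dA=\frac i2\,\omega\wedge\bar\omega$. By Rauch's variational formula, the derivative of the Hodge filtration along the Teichm\"uller disc of $(X,\omega)$ is a non-zero multiple of the symmetric form
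\[
B_\omega(a,b)=\int_X \frac a\omega\,\frac b\omega\,dA ,
\]
see \cite{Forni}. As in that paper, the definition gives
\begin{equation}\label{eq:B}
B_\omega(a,\omega)=(a,\omega),\qquad\text{and}\qquad |B_\omega(a,a)|<(a,a)\quad\text{if } a\notin\IC\omega .
\end{equation}
Indeed, equality would force the meromorphic function $(a/\omega)^2$ to have constant argument.

\paragraph{Coverings at a very general point.}
Fix a small contractible open set $U\subset\cN$. Over $U$ we identify the cohomology groups of the fibers, and we identify $U$ with an open subset of $V$ by the class of $\omega$. For a rational subspace $R\subset H^1(X;\IQ)$, the points of $U$ at which $R$ is a Hodge substructure form a closed analytic subset. A point is \emph{very general} if it lies on none of these subsets other than $U$ itself. There are countably many subspaces $R$, so very general points are dense.

\begin{lemma}\label{lem:cover}
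Let $(X,\omega)\in U$ be very general, and let $\pi\colon X\to Y$ be a non-constant map of compact Riemann surfaces. If the trace $\Tr_\pi\omega$ is not zero, then $\omega$ is the pullback of a one-form on $Y$.
\end{lemma}

\begin{proof}
Let $P$ be the $Q$-orthogonal projection onto $\pi^*H^1(Y)$. On one-forms it is $(\deg\pi)^{-1}\pi^*\Tr_\pi$. Since the point is very general, the constant endomorphism $P$ preserves the Hodge filtration on all of $U$. It therefore commutes with the derivative of that filtration, which means that $B_\omega(Pa,b)=B_\omega(a,Pb)$. For $a=P\omega$ we obtain
\[
B_\omega(a,a)=B_\omega(a,\omega)=(a,\omega)=(a,a).
\]
By \eqref{eq:B}, $P\omega$ is a multiple of $\omega$. It is non-zero and $P$ is a projection, so $P\omega=\omega$.
\end{proof}

\section{The flow in a holomorphic direction}\label{sec:flow}

In this section we construct the vector field $\delta$ and the function $f$. Choose a holomorphic section $\alpha$ of $F$ over $U$ that is everywhere independent of $\omega$. Since $U$ is open in $V$, we may also regard $\alpha$ as a vector field on $U$. For the Gauss--Manin connection $\nabla$ we then have $\nabla_\alpha[\omega]=[\alpha]$.

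\subsection{The Hodge structure moves along the flow}

\begin{prop}\label{prop:moves}
On a dense open subset of $U$ we have $\nabla_\alpha[\alpha]\notin F$.
\end{prop}

\begin{proof}
Otherwise $\nabla_\alpha[\alpha]\in F$ on all of $U$, by analyticity. Then the plane $F\subset V$ is constant along the integral curves of $\alpha$. It is also unchanged when $\omega$ is rescaled.

The rational Hodge structure $V$ defines an abelian surface, a quotient of $\Jac(X)$, which is polarized by $Q$. After passing to a finite cover of $\cN$, we obtain a morphism $\Phi\colon\cN\to\cA$ to a fine moduli space of polarized abelian surfaces with level structure. The variety $\cA$ is smooth of dimension three. By the first paragraph $\Phi$ has rank at most two, so the Zariski closure $S$ of its image has dimension at most two.

The form $\omega$ lifts $\Phi$ to a morphism $\Psi$ from $\cN$ to the total space $\Omega S$ of the Hodge bundle over $S$. The periods of $\omega$ on the abelian surface are local coordinates on $\cN$. Hence the image of $\Psi$ has dimension four. It follows that $\dim S=2$ and that $\Psi$ is dominant. We can thus choose a smooth point $A\in S$ such that the image of $\Psi$ contains a non-empty Zariski open subset of $H^0(A,\Omega^1_A)$. Call a line in $H^0(A,\Omega^1_A)$ \emph{good} if it contains a point of this image. All but finitely many lines are good.

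The cotangent space of $\cA$ at $A$ is $\mathrm{Sym}^2H^0(A,\Omega^1_A)$. Let $q\neq0$ be an element that is conormal to $S$. Take an orthonormal basis $\omega_1,\omega_2$ of $H^0(A,\Omega^1_A)$ whose two vectors span good lines, and write
\[
q=a\,\omega_1^2+b\,\omega_1\omega_2+c\,\omega_2^2 .
\]
There is a point $(X,\omega)\in\cN$ over $A$ with $\omega\in\IC\omega_1$. The Teichm\"uller disc through this point is mapped into $S$, so $B_\omega$ annihilates $q$. By \eqref{eq:B} we have $|B_\omega(\omega_1,\omega_1)|=1$, $B_\omega(\omega_1,\omega_2)=0$ and $|B_\omega(\omega_2,\omega_2)|<1$. Therefore $|a|\leq\theta_1|c|$ for some $\theta_1<1$. A point of $\cN$ over the line $\IC\omega_2$ gives in the same way $|c|\leq\theta_2|a|$ with $\theta_2<1$.

Consequently $a=c=0$, and $\omega_1$ is a linear factor of $q$. This holds for all but finitely many lines $\IC\omega_1$, which is absurd.
\end{proof}

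Fix a very general point of $U$ at which $\nabla_\alpha[\alpha]\notin F$. Parametrize the integral curve of $\alpha$ through it by a small disc $\Delta$ with coordinate $s$, so small that $\nabla_\alpha[\alpha]\notin F$ on all of $\Delta$. A proper analytic subset of $U$ that misses our point meets $\Delta$ in a discrete set. So all but countably many points of $\Delta$ are very general.

Let $\cX\to\Delta$ be the family of curves, with fibers $X_s$, and let $y_1,\dots,y_n$ be the sections given by the zeros of $\omega$. We write $d$ for the differential along the fibers and a prime for $d/ds$. The classes $[\omega]'$ and $[\alpha]$ both lie in $T\cN$, by Theorem~\ref{thm:Filip}, and they have the same image in $V$. Hence
\begin{equation}\label{eq:flow}
[\omega]'=[\alpha]\qquad\text{in } H^1(X,Z;\IC).
\end{equation}

\subsection{Lifting the flow to the universal curve}

Consider the multivalued holomorphic functions
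\[
z(x)=\int_{y_1}^x\omega\qquad\text{and}\qquad w(x)=\int_{y_1}^x\alpha
\]
on $\cX$, where both integrals are taken along the same path in a fiber. Away from the zeros, $(s,z)$ is a system of local coordinates. We define a vector field $\delta$ there by
\begin{equation}\label{eq:delta}
\delta s=1,\qquad \delta z=w .
\end{equation}
Changing the path adds a period $\int_\gamma\omega$ to $z$ and adds $\int_\gamma\alpha=(\int_\gamma\omega)'$ to $w$. So $\delta$ does not depend on the path.

\begin{lemma}\label{lem:local}
The vector field $\delta$ is meromorphic on $\cX$. Let $y$ be a zero section of order $m$.
\begin{enumerate}
\item[(i)] If $m=1$, then $\delta$ is holomorphic near $y$. If moreover $\alpha$ vanishes along $y$, then $\delta$ is tangent to $y$.
\item[(ii)] For $j\geq2$, every branch of $\delta^jz$ has a pole of order at most $(j-1)m-1$ along $y$.
\item[(iii)] If $\delta^2z$ has a pole along $y$, then the pole orders of $\delta^2z,\delta^3z,\dots$ along $y$ are strictly increasing.
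\end{enumerate}
\end{lemma}

\begin{proof}
Near $y$ choose coordinates $(s,t)$ in which $y=\{t=0\}$ and $\omega=d(t^{m+1})$. Then
\[
z=z|_y+t^{m+1}\qquad\text{and}\qquad w=w|_y+w_0(s,t),
\]
where $w_0=a(s)t^k+O(t^{k+1})$ with $k\geq1$ and $a$ not identically zero. The function $z|_y$ is a relative period, so $(z|_y)'=w|_y$ by \eqref{eq:flow}. Thus \eqref{eq:delta} says that $\delta(t^{m+1})=w_0$, that is
\begin{equation}\label{eq:local}
\delta=\frac{\partial}{\partial s}+\frac{w_0}{(m+1)\,t^m}\,\frac{\partial}{\partial t}.
\end{equation}
This proves meromorphy. It also proves (i), since $\alpha=dw_0$ vanishes along $y$ exactly when $k\geq2$.

By \eqref{eq:local}, $\delta$ sends a holomorphic function to one with a pole of order at most $m-1$, and it raises the order of a pole by at most $m$. As $\delta z=w$ is holomorphic, (ii) follows.

Up to a holomorphic function, $\delta^2z=\delta w$ equals $w_0\,\partial_tw_0/((m+1)t^m)$, which has order $2k-m-1$ along $y$. If this order is negative, then $k\leq m$. In that case \eqref{eq:local} shows that $\delta$ raises the order of every pole along $y$ by exactly $m+1-k>0$. This proves (iii).
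\end{proof}

The vector field $\delta$ acts on relative meromorphic one-forms by the Lie derivative,
\begin{equation}\label{eq:Lie}
\delta(\varphi\,d\psi)=(\delta\varphi)\,d\psi+\varphi\,d(\delta\psi).
\end{equation}
In particular $\delta\omega=\alpha$. A closed loop that avoids the zeros can be transported to nearby fibers by the flow of $\delta$. Hence for a relative holomorphic form $\beta$, the periods of $\delta\beta$ are the derivatives of the periods of $\beta$.

\subsection{The Picard--Fuchs equation}

The plane $F$ is Lagrangian in $V$, so $Q([\omega],[\omega]')=0$. Differentiating twice gives
\[
Q([\omega],[\omega]'')=0,\qquad Q([\omega],[\omega]''')=-Q([\omega]',[\omega]'').
\]
The class $[\omega]''=\nabla_\alpha[\alpha]$ is orthogonal to $[\omega]$ and does not lie in $F$. So $Q([\omega]',[\omega]'')$ vanishes nowhere. The Gram matrix of $[\omega],[\omega]',[\omega]'',[\omega]'''$ is therefore invertible, and these classes are a basis of $V$. There is consequently an operator
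\[
L=\delta^4+a_3\delta^3+a_2\delta^2+a_1\delta+a_0,\qquad a_i\in\mathcal{O}(\Delta),
\]
that annihilates all absolute periods of $\omega$. Here $\delta$ acts on functions of $s$ as $d/ds$. Since $p$ is injective on $T\cN$, the operator $L$ annihilates the relative periods as well. We put
\[
f=Lz .
\]

\begin{prop}\label{prop:f}
We have $N\geq2$. The function $f$ is single-valued and meromorphic on $\cX$, and it has the following properties.
\begin{enumerate}
\item[(i)] It is non-constant on the general fiber, and $df=L\omega$.
\item[(ii)] For $j\geq0$, the degree of $\delta^jf$ on the general fiber is at most $(j+3)N-1$.
\item[(iii)] It vanishes along every simple zero of $\omega$ along which $\alpha$ vanishes.
\end{enumerate}
\end{prop}

\begin{proof}
Two branches of $z$ differ by a period, which $L$ annihilates. So $f$ is single-valued. It is meromorphic by Lemma~\ref{lem:local}, and $df=L\omega$ by \eqref{eq:Lie}.

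The form $\delta\alpha=d(\delta^2z)$ represents the class $[\omega]''$, which lies in $V$ but not in $F$. So this form is not holomorphic, and $\delta^2z$ has a pole along some zero $y$. By Lemma~\ref{lem:local}(i) this zero is multiple, whence $N\geq2$. By Lemma~\ref{lem:local}(iii), the term $\delta^4z$ has a pole of higher order along $y$ than the other terms of $Lz$. Hence $f$ has a pole along $y$, which proves (i).

The function $\delta^jf$ is a combination of $z,\delta z,\dots,\delta^{j+4}z$ with coefficients in $\mathcal O(\Delta)$. By Lemma~\ref{lem:local} it has no pole at the simple zeros, and a pole of order at most $(j+3)m-1$ at a zero of order $m\geq2$. Summing over the multiple zeros gives (ii).

In the situation of (iii), $\delta$ is tangent to the zero section $y$. So $f|_y=L(z|_y)$, and this vanishes because $z|_y$ is a relative period.
\end{proof}

\section{Bounding the genus}\label{sec:genus}

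In this section we study the subfield generated by $f$ and its derivatives, and we prove Theorem~\ref{thm:genus}.

\paragraph{The differential field generated by $f$.}
Let $\mathbf{k}$ be the field of meromorphic functions on $\Delta$, and let $E$ be the field of meromorphic functions on $\cX$. Then $E$ is a function field of one variable over $\mathbf k$, of genus $g$, and $\delta$ is a derivation of $E$ that preserves $\mathbf k$. Consider the subfields
\[
K_j=\mathbf{k}(f,\delta f,\dots,\delta^jf),\qquad e_j=[E:K_j].
\]
By Proposition~\ref{prop:f} we have $e_0\leq 3N-1$. Let $J$ be the least index with $K_{J+1}=K_J$, and put $K=K_J$ and $e=e_J$. The field $K$ is preserved by $\delta$. Let $h_j$ be the genus of $K_j$ and put $h=h_J$.

These fields and their inclusions are defined by finitely many elements of $\mathbf k$. For $s$ outside a discrete subset of $\Delta$, they specialize to coverings of compact Riemann surfaces with the same genera and degrees. In particular, $K\subset E$ specializes to a covering
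\[
\pi_s\colon X_s\to Y_s
\]
of degree $e$ onto a surface of genus $h$.

\begin{prop}\label{prop:h}
We have $eh\leq 4N(3N-2)$.
\end{prop}

\begin{proof}
We use Castelnuovo's inequality \cite[Theorem~3.11.3]{Sti}. It states that if a function field is the compositum of two subfields of genera $g_1,g_2$ and of indices $n_1,n_2$, then its genus is at most
\[
n_1g_1+n_2g_2+(n_1-1)(n_2-1).
\]
For $1\leq j\leq J$, the field $K_j$ is the compositum of $K_{j-1}$ and the rational function field $\mathbf k(\delta^jf)$. The first has index $q_j=e_{j-1}/e_j\geq2$. The second has index at most $(j+3)N/e_j$, by Proposition~\ref{prop:f}(ii). Multiplying Castelnuovo's inequality by $e_j$ gives
\[
e_jh_j\leq e_{j-1}h_{j-1}+(q_j-1)(j+3)N .
\]
Now $h_0=0$, and $j+3\leq4\cdot2^{j-1}\leq4q_1\cdots q_{j-1}$. Summing over $j$, we find
\[
eh\leq 4N\sum_{j=1}^J(q_j-1)\,q_1\cdots q_{j-1}=4N(q_1\cdots q_J-1).
\]
Finally $q_1\cdots q_J=e_0/e\leq3N-1$.
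\end{proof}

\paragraph{Descent and ramification.}
It remains to compare the genus of $X_s$ with that of $Y_s$.

\begin{prop}\label{prop:ram}
For general $s$, the forms $\omega$ and $\alpha$ on $X_s$ are pulled back from $Y_s$, and the ramification divisor of $\pi_s$ has degree at most $4N-1$.
\end{prop}

\begin{proof}
Since $\delta$ preserves $K$ and the extension $E/K$ is finite and separable, $\delta$ commutes with the trace $\Tr\colon E\to K$. Every relative meromorphic one-form can be written as $\varphi\,df$ with $\varphi\in E$, and its trace is $(\Tr\varphi)\,df$. As $f$ and $\delta f$ lie in $K$, formula \eqref{eq:Lie} shows that $\delta$ also commutes with the trace of one-forms. Therefore
\[
L(\Tr\omega)=\Tr(L\omega)=\Tr(df)=e\,df\neq0 .
\]
So $\Tr\omega$ is non-zero on all fibers outside a discrete set. By Lemma~\ref{lem:cover}, the equality $\Tr\omega=e\,\omega$ holds on all but countably many fibers, hence identically. Applying $\delta$ gives $\Tr\alpha=e\,\alpha$. This proves the first claim.

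It follows that the ramification divisor of $\pi_s$ is bounded above by the divisor of $\omega$ and by the divisor of $\alpha$. Its part supported at the multiple zeros of $\omega$ has degree at most $N$. The remaining part is reduced, and consists of simple zeros of $\omega$ at which $\alpha$ vanishes. For general $s$, the form $\alpha$ vanishes at $y_i(s)$ only if it vanishes along the whole section $y_i$. By Proposition~\ref{prop:f}(iii), each of these points is then a zero of $f$. There are at most $3N-1$ of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
We have $N\geq2$ by Proposition~\ref{prop:f}. The Riemann--Hurwitz formula for $\pi_s$ and Proposition~\ref{prop:ram} give
\[
2g-2\leq e(2h-2)+4N-1\leq 2eh-2+4N-1 .
\]
By Proposition~\ref{prop:h} we conclude that $g<eh+2N\leq12N^2-6N$.
\end{proof}

\section{Finiteness in strata of small codimension}

\subsection{The general case}

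\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $g\geq12N^2$, then by Theorem~\ref{thm:genus} the stratum contains no arithmetic invariant subvariety of rank two and dimension four. Finiteness follows from Theorem~\ref{thm:EFW}.
\end{proof}

\subsection{The stratum $\omoduli(2,1^{2g-4})$}

Here $\delta$ has a single simple pole. This lets us replace the function $f$ by the part of the Jacobian complementary to $V$.

\begin{proof}[Proof of Theorem~\ref{thm:codimone}]
By Theorem~\ref{thm:EFW} it suffices to show that, for $g\geq5$, the stratum contains no subvariety $\cN$ as above. Suppose that it does, and keep the notation of \S\ref{sec:flow}. Let $y$ be the double zero. The proof of Proposition~\ref{prop:f} shows that $\delta^2z$ has a pole along $y$. Its order there is $2k-3$, so $k=1$. Thus $\alpha=(a+O(t))\,dt$, where $a$ is not identically zero.

The orthogonal complement $V^\perp$ is a flat rational Hodge substructure. Let $W$ be the bundle over $\Delta$ of holomorphic one-forms with class in $V^\perp$. It has rank $g-2$. Let $\beta=(b+O(t))\,dt$ be a holomorphic section of $W$. The form $\delta\beta$ is holomorphic away from $y$, and by \eqref{eq:local} it is given near $y$ by
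\[
\delta\beta=d\varphi,\qquad \varphi=\frac{ab}{3t}+O(1).
\]
Its class is $[\beta]'$, which lies in $V^\perp$. The reciprocity law for differentials of the first and second kind gives
\[
0=Q([\delta\beta],[\alpha])=\pm2\pi i\,\Res_y(\varphi\alpha)=\pm\frac{2\pi i}{3}\,a^2b .
\]
Hence $b=0$, and $\delta\beta$ is again a holomorphic section of $W$.

So $W$ is flat, and the quotient $B$ of $\Jac(X_s)$ defined by $V^\perp$ is an abelian variety of dimension $g-2$ that does not depend on $s$. If $\beta$ is a flat section of $W$, then $\delta\beta$ is holomorphic with vanishing periods, so $\delta\beta=0$. Shrink $\Delta$ and take an integral curve of $\delta$ as base point for the Abel--Jacobi maps $X_s\to B$. These maps are then constant along the integral curves of $\delta$. Their images are irreducible curves with an open piece in common, so they coincide. Let $Y$ be the normalization of the common image. This image generates $B$, so $Y$ has genus at least $g-2$.

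By Proposition~\ref{prop:moves} the surfaces $X_s$ vary in moduli. The fixed surface $Y$ has only finitely many unramified coverings of each degree. Hence $X_s\to Y$ is ramified for general $s$, and in particular has degree at least two. The Riemann--Hurwitz formula gives $2g-2>2(2g-6)$. This means $g<5$, a contradiction.
\end{proof}

\end{document}
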